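\documentclass[11pt]{article}

\usepackage{latexsym,amssymb,amsmath,amsthm}
\usepackage{indentfirst}
\usepackage{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand\thetheoremalph{\Alph{theoremalph}}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{Vol}
\newcommand\htop{h_{\rm top}}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\cC{\mathcal C}
\newcommand\cU{\mathcal U}
\newcommand\cN{\mathcal N}
\newcommand\cW{\mathcal W}

\begin{document}

\title{Minimal entropy and volume growth of $C^r$ maps\\ on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
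\maketitle

\begin{abstract}
Let $M$ be a closed simply connected manifold and let $1\le r<\infty$. We prove that in every homotopy class of self-maps of $M$, the least topological entropy of a $C^r$ map is $\log^+|\deg|$. So, in contrast with the $C^\infty$ case, the volume growth imposed by homology in intermediate degrees forces no entropy. In particular, Shub's entropy conjecture fails for noninvertible $C^r$ maps in dimension four.
\end{abstract}

\section{Introduction}

Entropy and the growth of volumes are two ways to measure the complexity of a smooth map. In one direction they can be compared under mild regularity. Przytycki \cite{Prz80} and Newhouse \cite{New88} bounded entropy from above by volume growth in class $C^{1+\alpha}$. For diffeomorphisms, Cogswell \cite{Cog00} located this growth on local unstable manifolds, and Zang \cite{Zan22} obtained such a bound for each of the Ledrappier--Young partial entropies. The converse inequality is due to Yomdin \cite{Yom87} and needs $C^\infty$ smoothness: under a $C^r$ map of zero entropy, a particular submanifold can grow exponentially.

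The growth that is visible in homology is more robust, since it is shared by all cycles in a class and by all maps in a homotopy class. Shub's entropy conjecture \cite{Shu74,Shu06} predicts that it always produces entropy. That is, every $C^1$ self-map $f$ of a closed manifold should satisfy
\begin{equation}\label{shub}
\htop(f)\ge\log\rho(f),
\end{equation}
where $\rho(f)$ is the spectral radius of $f$ on real homology. Manning \cite{Man75} proved the bound given by the first homology group. Misiurewicz and Przytycki \cite{MP77} proved the one given by the top group: on a closed orientable manifold, every $C^1$ map satisfies
\begin{equation}\label{mp}
\htop(f)\ge\log^+|\deg f|,\qquad \log^+a\triangleq\log\max\{1,a\}.
\end{equation}
Inequality \eqref{shub} holds for $C^\infty$ maps \cite{Yom87} and for $C^1$ diffeomorphisms away from tangencies \cite{LVY13}. A recent preprint of OpenAI \cite{OAI26} gives a counterexample. It is a noninvertible $C^1$ map of zero entropy on a manifold $S^1\times(S^2)^{q+1}$ of dimension at least five, and it uses the circle as a clock.

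This raises the question of how much entropy a homotopy class does force in finite smoothness. We answer it for all simply connected manifolds.

\begin{maintheorem}
Let $M$ be a closed simply connected smooth manifold and let $1\le r<\infty$. In every homotopy class of maps $M\to M$, the topological entropy of $C^r$ maps has a minimum, and this minimum is the Misiurewicz--Przytycki bound $\log^+|\deg|$.
\end{maintheorem}

The theorem follows from a local statement, Theorem \ref{block}, which replaces a horseshoe by a set of zero entropy with the same action on homology. We first introduce the notions needed to state it.

\subsection{Definitions}

Throughout, $r\ge1$ is a fixed integer and measures are Borel probability measures. An ergodic measure is \emph{periodic} if it is carried by a periodic orbit.

A \emph{full orbit} of a continuous map $G$ is a sequence $(\xi_n)_{n\in\Z}$ with $G(\xi_n)=\xi_{n+1}$. We write $\Inv(N)$ for the union of the full orbits contained in a set $N$. A compact set $\Lambda$ is \emph{isolated} if $\Lambda=\Inv(N)$ for some neighborhood $N$ of $\Lambda$, called an isolating neighborhood. Every smaller neighborhood is then isolating too. For a subset of a product, a subscript denotes a fiber, as in $\Lambda_s=\{x:(x,s)\in\Lambda\}$.

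\begin{Definition}
A \emph{standard pair} of dimension $d$, index $k$ and rank $q$ is a pair
$$P=Q\times Q'\times[0,2],\qquad E=\big((Q\setminus O)\times Q'\times\{0\}\big)\cup\big(\Sigma\times Q'\times[0,2]\big).$$
Here $Q\subset\R^k$ and $Q'\subset\R^{d-k-1}$ are compact boxes and $\Sigma$ is a union of faces of $Q$. The set $O$ is a union of open boxes $O_1,\dots,O_q$ whose closures lie in $\inte Q$ and have disjoint projections on the first axis.
\end{Definition}

Such a pair deformation retracts onto a copy of $(Q,Q\setminus O)$. So it has the homotopy type of a bouquet of $q$ pairs $(D^k,S^{k-1})$, and the boxes $O_i$ give a basis of $H_k(P,E;\Z)\cong\Z^q$.

\subsection{Main results}

\begin{theoremalph}\label{block}
Let $2\le k\le d-2$ and let $A$ be a $q\times q$ integer matrix. There are a standard pair $(P,E)$ of dimension $d$, index $k$ and rank $q$, and a continuous map $F:P\to P$, such that:
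\begin{enumerate}
\item $F^{-1}(E)$ is a neighborhood of $E$, and $F$ acts on $H_k(P,E;\Z)$ by $A$;
\item $\Omega\triangleq\Inv(P\setminus E)$ is a compact subset of $\inte P$, and $F$ is $C^r$ near $\Omega$;
\item every ergodic measure on $\Omega$ is periodic.
\end{enumerate}
\end{theoremalph}

We will insert one such map at each level of a handle decomposition.

\begin{theoremalph}\label{global}
Let $M$ be a closed simply connected smooth manifold of dimension $d\ge2$. Every continuous map $f_0:M\to M$ is homotopic to a $C^r$ map $f$ with
$$\htop(f)=\log^+|\deg f_0|.$$
If $|\deg f_0|\le1$, then $f$ can be chosen so that all its ergodic measures are periodic.
\end{theoremalph}

Together with \eqref{mp}, this gives the Main Theorem. It also decides the entropy conjecture class by class.

\begin{theoremalph}\label{four}
On a closed simply connected manifold, inequality \eqref{shub} holds for all $C^r$ maps homotopic to $f_0$ if and only if $\rho(f_0)=\max\{1,|\deg f_0|\}$.

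Moreover, there is a $C^r$ map $f$ of $S^2\times S^2$ with $\htop(f)=0$ such that
$$\liminf_{n\to\infty}\frac1n\log\vol(f^n|_\gamma)\ge\log2$$
for every closed surface $\gamma$ homologous to the first factor. Volume is counted with multiplicity.
\end{theoremalph}

The first assertion is immediate from the Main Theorem. For the second, apply Theorem \ref{global} to $(z,w)\mapsto(z^2,w_0)$ and integrate the area form of the first factor over $f^n|_\gamma$. In the same way, every automorphism of a K3 surface is homotopic to a $C^r$ map of zero entropy.

\subsection{Remarks}

A closed simply connected manifold of dimension less than four has no intermediate homology. So the dimension of the example in Theorem \ref{four} is the least possible among simply connected manifolds. By Yomdin's theorem, $r=\infty$ must be excluded. Our maps are noninvertible and the proof uses this. We prove nothing about diffeomorphisms; see \cite{WW26} for recent work on minimal entropy in smooth isotopy classes.

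The example on $S^2\times S^2$ has Lefschetz numbers $1+2^n$, so it must have infinitely many periodic points \cite{SS74}. In \cite{OAI26} the circle factor makes all Lefschetz numbers vanish. Without such a factor, the construction has to produce the periodic orbits.

Here is the plan for Theorem \ref{block}. We deform a planar horseshoe with matrix $A$ along a path of maps $g_s$, $0\le s<1$, so that its orbits spend more and more time near a set of zero entropy. Finitely many periodic orbits are left behind at each step. The path converges in the $C^r$ topology as $s\to1$. We then let $s$ and a second parameter $y$ drift slowly, in such a way that no invariant measure survives except periodic ones.

Several ingredients come from earlier work. Oscillations that are $C^r$-small, and are later amplified near a fixed point, go back to Misiurewicz \cite{Mis73} and also drive the example of \cite{OAI26}. A drift of one sign that vanishes on a prescribed set was used by Lin and Tian \cite{LT26} to remove invariant measures. Continuation of isolated sets is due to Conley \cite{Con78}. The operation on paths in Section \ref{codes} is modeled on the elementary operations on polynomial matrices in symbolic dynamics \cite{BW04,BS16}. Working one level of handles at a time follows Shub and Sullivan \cite{SS75}.

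\section{Basic properties}

We collect three elementary facts. The first is a criterion for isolation.

\begin{Lemma}\label{return}
Let $(g_t)_{t\in[0,1]}$ be a continuous family of maps of $\R^2$. Let $S$ be compact and let $C\subset S$ be a finite disjoint union of compact sets $C_a$. Assume that there are integers $n_a\ge1$ such that, for all $t$, every point of $C_a$ first returns to $S$ at time $n_a$. Assume also that the return map $R_t:C\to S$ satisfies
$$R_t(C)\cap R_t^{-1}(C)\subset\inte C.$$
Let $\Lambda_t$ be the union of the forward $g_t$-orbits of the points that lie on a full $R_t$-orbit in $C$. Then $\Lambda=\{(x,t):x\in\Lambda_t\}$ is isolated for $(x,t)\mapsto(g_t(x),t)$.
\end{Lemma}

\begin{proof}
The set $\Lambda$ is compact because $R_t(x)$ is continuous on $C\times[0,1]$. Let $N$ be the set of $(x,t)$ such that the orbit of $x$ first meets $S$ at a time in $[0,\max n_a]$, and at a point of $\inte C$. This set is open and contains $\Lambda$. A full orbit in $N$ visits $S$ with bounded gaps and only at points of $C$, so it lies in $\Lambda$.
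\end{proof}

Let $g$ be a continuous map of a compact metric space and let $\Lambda=g(\Lambda)$ be compact. A nonempty set $\Lambda'\subset\Lambda$ is an \emph{attractor of $\Lambda$} if $\Lambda'=\bigcap_{n\ge0}g^n(Y)$ for a compact neighborhood $Y$ of $\Lambda'$ in $\Lambda$ with $g(Y)\subset Y$. The case $\Lambda'=\Lambda$ is allowed.

\begin{Lemma}\label{attractor}
An attractor of $\Lambda$ has arbitrarily small open neighborhoods $W$ in the ambient space such that $g(\overline W\cap\Lambda)\subset W$.
\end{Lemma}

\begin{proof}
The function $\ell(x)=\sup_{n\ge0}(2-2^{-n})\dist(g^n(x),\Lambda')$ is continuous on $Y$, and $\ell\circ g<\ell$ outside $\Lambda'$. For small $\varepsilon$, the set $Y'=\{\ell\le\varepsilon\}$ is therefore a small neighborhood of $\Lambda'$ in $\Lambda$ that is mapped into its relative interior. Take for $W$ a thin neighborhood of $g(Y')$.
\end{proof}

Let $N$ be a compact subset of a closed manifold $M$. We call a continuous map $f$ \emph{tame on $N$} if $f(N)\subset\inte N$ and $f$ is $C^r$ near the chain recurrent set of $f|_N$.

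\begin{Lemma}\label{tame}$ $
\begin{enumerate}
\item Let $f$ be tame on $N'\subset N$, with $f(N)\subset\inte N$. If $f$ is $C^r$ near $\Inv(N\setminus N')$, then $f$ is tame on $N$. Each ergodic measure on $N$ is carried by $N'$ or by $\Inv(N\setminus N')$.
\item If $f$ is tame on $M$, it is homotopic to a $C^r$ map $\tilde f$ that coincides with $f$ on the support of every $\tilde f$-invariant measure.
\end{enumerate}
\end{Lemma}

\begin{proof}
A chain recurrence class that meets $N'$ is a class of $f|_{N'}$. Every other class is a union of full orbits in $N\setminus N'$. This proves the first item.

For the second, let $V$ be a compact neighborhood of the chain recurrent set near which $f$ is $C^r$. For small $\varepsilon$, all periodic $\varepsilon$-pseudo-orbits of $f$ lie in $V$. Take a $C^r$ map that equals $f$ on $V$ and is $\varepsilon/2$-close to $f$. It is homotopic to $f$, and its recurrent points lie in $V$.
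\end{proof}

We will also use Whitney's theorem that every closed set is the zero set of a smooth nonnegative function.

\section{Proof of Theorem \ref{block}}

Until Section \ref{higher} we take $d=4$ and $k=2$.

\subsection{Lengthening the return times}\label{codes}

Choose a finite directed graph with vertices $1,\dots,q$ and a sign on each edge, so that the signs of the edges from $i$ to $i'$ add up to $A_{i'i}$. After adding two loops of opposite signs at each vertex, we may assume that every vertex has an outgoing edge. A path $a$ has a length $|a|\ge1$, an origin $a^-$ and an end $a^+$.

Choose disjoint compact intervals $\hat I_i\subset(1,2)$ and compact intervals $I_i\subset\inte\hat I_i$. Choose smooth functions $\omega_i$ supported in $\hat I_i$, with $\omega_i(u)=u$ on $I_i$. For the edges $e$, choose disjoint compact intervals $\hat J_e\subset\inte I_{e^-}$. Let $G_e$ be the affine map that sends $\hat J_e$ onto $\hat I_{e^+}$ and whose slope has the sign of $e$. For a path $a=e_1\cdots e_n$, put
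$$G_a=G_{e_n}\circ\dots\circ G_{e_1},\quad \hat J_a=G_a^{-1}(\hat I_{a^+}),\quad J_a=G_a^{-1}(I_{a^+}),\quad W_a=\omega_{a^+}\circ G_a.$$
Thus $W_a$ is supported in $\hat J_a$ and equals $G_a$ on $J_a$. We have $\hat J_{ab}\subset\inte J_a$, and
\begin{equation}\label{boundary}
G_a(\partial J_a)\cap J_b=\emptyset\quad\text{for all paths }a,b.
\end{equation}

We define finite sets of paths $\cC_l$ by induction. Let $\cC_1$ be the set of edges. Given $\cC_l$, choose a shortest path $e\in\cC_l$, let $n_l=|e|$, and put
$$\cC_{l+1}=(\cC_l\setminus\{e\})\cup\{eb:\ b\in\cC_l,\ b^-=e^+\}.$$
When $e$ is a closed path, $b=e$ is allowed. By induction, no element of $\cC_l$ is an initial part of another one, so the intervals $\hat J_a$, $a\in\cC_l$, are disjoint. Also, every vertex is the origin of some element of $\cC_l$.

Let $m\ge2$ bound the number of edges and the absolute values of the slopes of the edge maps. Step $l$ removes a path of length $n_l$ and adds only longer ones. So $n_l=n$ for at most $m^n$ values of $l$, and
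\begin{equation}\label{sum}
n_l\to\infty,\qquad\sum_l(2m)^{-n_l}\le1.
\end{equation}
Set
$$\lambda=(2m)^{2r+1}\ge64,\qquad \Phi_l=\sum_{a\in\cC_l}\lambda^{1-|a|}W_a.$$
Since $\|W_a\|_{C^r}\le{\rm const}\cdot m^{r|a|}$, summing over all paths of length at least $n$ gives
\begin{equation}\label{tail}
(2m)^{rn}\sum_{|a|\ge n}\lambda^{1-|a|}\|W_a\|_{C^r}\le{\rm const}\cdot2^{-n}.
\end{equation}

\subsection{A path of planar maps}

\begin{Proposition}\label{path}
There are a square $D=[-R,R]^2$, a $C^r$ map
$$D\times[0,2]\times[-1,2]\to\inte D,\qquad(x,s,y)\mapsto g_{s,y}(x),$$
a smooth function $\phi:[0,1)\to[0,1]$, and numbers $0=s_0<s_1<\cdots$ tending to $1$, with the following properties. Write $g_s=g_{s,\phi(s)}$.
\begin{enumerate}
\item[(P1)] For $s$ near $s_j$ we have $\phi(s)=\phi(s_j)$, and $g_{s,y}=g_{s_j}$ whenever $|y-\phi(s)|\le\frac13$.
\item[(P2)] On each $D\times[s_j,s_{j+1}]$, the map $(x,s)\mapsto(g_s(x),s)$ has an isolated set $\Lambda^j$, whose fibers are constant near the two ends. For $j\ge1$, the set $\Lambda^j_{s_j}$ is an attractor of $\Lambda^{j-1}_{s_j}$, and every ergodic measure on $\Lambda^{j-1}_{s_j}\setminus\Lambda^j_{s_j}$ is periodic.
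\item[(P3)] There is a compact set $K\subset D\times[0,1]$ that contains $(x,\phi(s))$ for all $(x,s)\in\bigcup_j\Lambda^j$. Every ergodic measure of $g_{1,y}$ on $K_y$ is periodic.
\item[(P4)] We have $\phi(0)=0$, $g_0(x_1,x_2)=(\Phi_1(x_1),0)$ and $\Lambda^0_0=\Inv(N_*)$, where $N_*=\{x\in D:\ x_1\in J_e\text{ for some edge }e\}$.
\end{enumerate}
\end{Proposition}

The function $\phi$ will oscillate between $0$ and $1$ infinitely often as $s\to1$.

\begin{proof}
\emph{Two background maps.} Let $g^0:\R^2\to\R^2$ be smooth, with
$$g^0(x)=\lambda x\ \text{ for }|x|\le3/\lambda,\qquad g^0(x)=0\ \text{ for }|x|\ge1/2.$$

Let $\T=\R/12\Z$. Embed the cylinder $Z=[-3,3]\times\T$ smoothly in the plane, by a map that is the identity on $[-3,3]^2$. We denote the coordinates on $Z$ by $(u,v)$, and the polar coordinates on the plane by $(\varrho,\theta)$. Choose a smooth map $c:\T\to\T$ with $c(v)=\lambda v$ for $|v|\le3/\lambda$, having a lift $\tilde c:[0,12]\to[0,12]$ such that
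$$\tilde c(v)>v\text{ on }(0,6),\qquad\tilde c=12\text{ on }[1,2],\qquad6\le\tilde c(v)<v\text{ on }(6,12).$$
Then $c=0$ on $[1,2]$, and every orbit of $c$ converges to a fixed point. Let $g^1:\R^2\to\R^2$ be a smooth map with compact support such that, on $Z$,
$$g^1(u,v)=(\lambda u,c(v))\in Z\ \text{ for }|u|\le2/\lambda,\qquad g^1(u,v)=0\ \text{ for }u\in[1,2].$$

\medskip
\emph{The path.} It consists of stages, each parametrized by $t\in[0,1]$. Stage $0$ is the linear interpolation from $x\mapsto(\Phi_1(x_1),0)$ to $g^0+(\Phi_1(\varrho),0)$. It is followed by rounds $l=1,2,\dots$ of five stages each. Round $l$ leads from $g^0+(\Phi_l(\varrho),0)$ to $g^0+(\Phi_{l+1}(\varrho),0)$.

Fix a smooth function $\psi:\R/2\pi\Z\to[0,\pi/2]$ that equals $\pi/2$ near $0$, equals $0$ near $\pi/2$, and is nonincreasing on $[0,\pi/2]$. Fix a smooth function $\zeta$ supported in $(-1,1)$ with $\zeta=1$ on $[-\frac12,\frac12]$. In round $l$, let $e$ be the path removed from $\cC_l$, and put
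$$n=|e|,\qquad w=\lambda^{1-n}W_e,\qquad\Phi'=\Phi_l-w,\qquad\Phi''=\Phi_{l+1}-\Phi'.$$
Functions of $(u,v)$ are extended by zero outside $Z$, and sums are taken in $\R^2$. The five stages are:
\begin{enumerate}
\item $g^0+(\Phi'(\varrho),0)+w(\varrho)\big(\cos(t\psi(\theta)),\,\sin(t\psi(\theta))\big)$;
\item the linear interpolation from the end of stage 1 to the start of stage 3;
\item $g^1+\big(\Phi'(u)+t\Phi''(u)+(1-t)\zeta(u)\Phi_l(v),\ w(u)\big)$;
\item $g^1+\big(\Phi_{l+1}(u),\ (1-t)w(u)\big)$;
\item the linear interpolation from the end of stage 4 to $g^0+(\Phi_{l+1}(\varrho),0)$.
\end{enumerate}
Stage 1 diverts the branch $e$ to the vertical axis. Stage 3 transfers the perturbation applied there back to the start of $e$. Stage 4 removes the detour, which is no longer needed.

\medskip
\emph{Parametrization and smoothness.} Let $[s_j,s_{j+1}]$, $j\ge0$, be the parameter intervals of the successive stages. Give the stages of round $l$ a length proportional to $(2m)^{-n_l}$, so that $s_j\to1$. This is possible by \eqref{sum}. Fix a smooth nondecreasing function $\tau$ with $\tau=0$ on $(-\infty,\frac13]$ and $\tau(1-y)=1-\tau(y)$. On $[s_j,s_{j+1}]$ put
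$$\sigma=\tau\Big(\frac{s-s_j}{s_{j+1}-s_j}\Big),\qquad t=\tau(\sigma).$$
Let $\phi$ be $0,\,0,\,\sigma,\,1,\,1,\,1-\sigma$ in the stages $0,1,\dots,5$ respectively. The map at parameter $s$ then has the form $g^0+\tau(\phi(s))(g^1-g^0)+\Delta_s$. Put $\Delta_s=0$ for $s\ge1$, and define
$$g_{s,y}=g^0+\tau(y)(g^1-g^0)+\Delta_s.$$

In round $l$, the term $\Delta_s$ involves only paths of length at least $n_l$. Each derivative in $s$ costs a factor ${\rm const}\cdot(2m)^{n_l}$. By \eqref{tail}, the $C^r$ norm of $(x,s)\mapsto\Delta_s(x)$ in round $l$ is at most ${\rm const}\cdot2^{-n_l}$, which tends to zero. So the family is $C^r$. Its values are bounded, and we take $D$ so large that its interior contains them and $Z$. Property (P1) is clear.

\medskip
\emph{The isolated sets.} In each stage we apply Lemma \ref{return} with $n_a=|a|$.

In stage 1, take $S=\{1\le\varrho\le2\}$ and $C_a=\{\varrho\in J_a\}$ for $a\in\cC_l$. For $1\le p\le|a|$, the $p$-th iterate of a point of $C_a$ has norm $\lambda^{p-|a|}G_a(\varrho)$. In polar coordinates, the return map on $C_a$ is
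\begin{equation}\label{polar}
R_t(\varrho,\theta)=\begin{cases}(G_a(\varrho),\,0)&\text{if }a\ne e,\\ (G_e(\varrho),\,t\psi(\theta))&\text{if }a=e.\end{cases}
\end{equation}
The last hypothesis of the lemma follows from \eqref{boundary}.

In stages 3 and 4, take $S=[1,2]\times\T$ and $C_a=J_a\times\T$ for $a\in\cC_{l+1}$. Let $(u,v)\in C_a$. If $a\in\cC_l\setminus\{e\}$, the $p$-th iterate is
\begin{equation}\label{axis}
(\lambda^{p-|a|}G_a(u),\,0)
\end{equation}
for $1\le p\le|a|$. Now let $a=eb$. In stage 3, the $p$-th iterate is
$$(t\lambda^{p-|a|}G_a(u),\ \lambda^{p-n}G_e(u))\qquad\text{for }1\le p\le n.$$
Since $G_e(u)\in J_b$, we have $c(G_e(u))=0$ and $\Phi_l(G_e(u))=\lambda^{1-|b|}G_a(u)$. At the next step the terms with factors $t$ and $1-t$ add up, so \eqref{axis} holds for $n<p\le|a|$. In stage 4, the $p$-th iterate lies in $Z$ and has first coordinate $\lambda^{p-|a|}G_a(u)$, for $1\le p\le|a|$. In all cases the first return occurs at time $|a|$ and sends $u$ to $G_a(u)$. Again \eqref{boundary} gives the last hypothesis.

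In stages 0, 2 and 5, take $S=[1,2]\times[-\delta_0,\delta_0]$ and $C_a=J_a\times[-\delta_0,\delta_0]$. Here $a\in\cC_1$ in stage 0, and $a\in\cC_{l+1}$ otherwise. The two maps being interpolated agree along the first $|a|$ steps of each orbit starting in $J_a\times\{0\}$. These steps send $(u,0)$ to $(G_a(u),0)$. Both maps send a neighborhood of $J_a\times\{0\}$ into the horizontal axis, except when $a=eb$ in stage 2. In that case they do so for a neighborhood of $\{0\}\times J_b$, which is reached at time $n$. Near the remaining intermediate points both maps equal $x\mapsto\lambda x$. Hence, for small $\delta_0$, every point of $C_a$ first returns to $S$ at time $|a|$, and it returns on the horizontal axis. Together with \eqref{boundary}, this gives the hypotheses of the lemma.

Let $\Lambda^j$ be the resulting isolated sets. Property (P4) holds. At every junction of two stages except the one between stages 1 and 2, all returns lie on the horizontal axis and the two fibers coincide.

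\medskip
\emph{The junction between stages 1 and 2.} Let $g$ be the map at this junction. Let $\Lambda^-$ and $\Lambda^+$ be the fibers coming from stage 1 and stage 2. By \eqref{polar} with $t=1$, the set of angles $\{0,\pi/2\}$ is preserved by the return map. Along a full orbit with angles in this set, the angle $\pi/2$ occurs exactly after the branch $e$ is taken at angle $0$, and it is followed by the angle $0$. So the visits at angle $0$ cut the itinerary into elements of $\cC_{l+1}$. It follows that $\Lambda^+$ is the union of the full orbits of $\Lambda^-$ whose angles all lie in $\{0,\pi/2\}$.

Let $Y_0$ be the set of points of $\Lambda^-$ whose first visit to the annulus has angle $0$ or $\pi/2$. It is compact and forward invariant, and $\bigcap_pg^p(Y_0)=\Lambda^+$. Since $\psi$ is constant near these two angles, $\Lambda^-\cap g^{-p}(Y_0)$ is a neighborhood of $Y_0$ in $\Lambda^-$ for large $p$. So $\Lambda^+$ is an attractor of $\Lambda^-$.

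An ergodic measure on $\Lambda^-\setminus\Lambda^+$ gives no mass to $Y_0$, so it uses only the branch $e$. Then $e$ is a closed path, and at each return $\varrho$ is the fixed point of the expanding map $G_e$. The angle evolves under the monotone map $\psi$ of $[0,\pi/2]$. Hence the measure is periodic. This proves (P2).

\medskip
\emph{The set $K$.} Put
$$K_0=\{\varrho\in[0,2/\lambda]\cup[1,2]\},\qquad K_1=\big([0,2/\lambda]\cup[1,2]\big)\times\T.$$
For $0<y<1$, let $K_y$ be the intersection of $K_0$ with the two nonnegative coordinate axes. This set lies in $K_0\cap K_1$, so $K$ is compact. The orbits computed above show that $K$ contains the required points.

For $0\le y<1$ we have $g_{1,y}=g^0$ on $K_y$, so an orbit that stays in $K_y$ ends at the origin. An orbit of $g_{1,1}=g^1$ that stays in $K_1$ ends in the circle $\{u=0\}$, where it converges to a fixed point. This proves (P3).
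\end{proof}

\subsection{Neighborhoods of the isolated sets}

Let $G(x,s)=(g_s(x),s)$ on $D\times[0,1)$. In this subsection, interiors and closures are relative to $D$ or to $D\times[0,1)$.

Choose compact intervals $I_i'\subset\inte I_i$ whose interiors together contain all the intervals $\hat J_e$. Choose an open set $U_*$ with $\overline{U_*}\subset\inte N_*$ that contains every $x\in N_*$ with $\Phi_1(x_1)\in\bigcup_iI_i'$. Then $\Lambda^0_0\subset U_*$. Choose $\kappa_j>0$ so that the intervals
$$T_j=[s_j-3\kappa_j,\,s_j+3\kappa_j]\cap[0,1)$$
are disjoint and the constancy statements of (P1) and (P2) hold on them.

\begin{Lemma}\label{tubes}
There are an open set $\cU$ and a closed set $\cN$ in $D\times[0,1)$ with $\overline\cU\subset\inte\cN$, and a continuous function $\delta$ with $0<\delta(s)\le(1-s)/2$, such that:
\begin{enumerate}
\item[(a)] $\cU_s=U_*$ and $\cN_s=N_*$ for $s<\kappa_0$. Also $\dist((x,\phi(s)),K)\le1-s$ for $(x,s)\in\overline\cU$ with $s\ge s_1$.
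\item[(b)] Every ergodic measure of $g_s$ on $\cN_s\setminus\cU_s$ is periodic.
\item[(c)] Let $(\xi_n)_{n\in\Z}$ be a sequence in $\cN$ with $|\xi_{n+1}-G(\xi_n)|\le\delta(s(\xi_n))$ for all $n$. Then $\xi_0\in\cU$ unless $s(\xi_0)\in T_j$ for some $j\ge1$. Moreover,
$$\xi_0\in\cU\ \text{ and }\ s(\xi_1)\le s(\xi_0)\quad\Longrightarrow\quad\xi_1\in\cU.$$
\end{enumerate}
\end{Lemma}

\begin{proof}
All parameter intervals are intersected with $[0,1)$. Extend $\Lambda^j$, with constant fibers, to an isolated set over $[s_j-2\kappa_j,s_{j+1}+\kappa_{j+1}]$. Choose compact isolating neighborhoods $\cN^j$ over these intervals, with $\cN^j\subset\cN^{j-1}$ where both are defined. This is possible because $\Lambda^j\subset\Lambda^{j-1}$ there.

Take a small open neighborhood of the extended set $\Lambda^j$, and let $\cU^j$ be its part over $(s_j-\kappa_j,s_{j+1})$. We may assume that $\overline{\cU^j}\subset\inte\cN^j$ and that the distance bound in (a) holds. For $j\ge1$, Lemma \ref{attractor} lets us also assume that over $(s_j-\kappa_j,s_j+2\kappa_j)$ the set $\cU^j$ has a constant fiber $V_j$ with
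$$g_{s_j}\big(\overline{V_j}\cap\Lambda^{j-1}_{s_j}\big)\subset V_j.$$
For $j=0$, take the fibers over $[0,2\kappa_0]$ inside $U_*$. Then add $N_*\times[0,2\kappa_0]$ to $\cN^0$ and add $U_*\times[0,\kappa_0)$ to $\cU^0$.

Put $\cN=\bigcup\cN^j$ and $\cU=\bigcup\cU^j$. Then (a) holds. Let $\mathcal I=\Inv(\cN)$. If $j\ge1$ and $s\in[s_j,s_j+\kappa_j]$, then $\mathcal I_s=\Lambda^{j-1}_{s_j}$ and $\cU_s\supset\Lambda^j_{s_j}$. For all other $s$ we have $\mathcal I_s\subset\cU_s$. So (b) follows from (P2).

We claim the following. \emph{If $\xi\in\mathcal I$, if $\xi'\in\cU$ is close enough to $\xi$, and if $\xi''$ is close enough to $G(\xi)$ with $s(\xi'')\le s(\xi')$, then $\xi''\in\cU$.} This is clear when $G(\xi)\in\cU$. Otherwise $\xi=(x,s)$ with $s\in[s_j,s_j+\kappa_j]$ and $x\notin\overline{V_j}$, for some $j\ge1$. A nearby point $\xi'$ of $\cU$ must then lie in $\cU^{j-1}$. This forces $s=s_j$ and $s(\xi'')\le s(\xi')<s_j$. Since $G(\xi)\in\Lambda^{j-1}$, we get $\xi''\in\cU^{j-1}$, as claimed.

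Now fix a compact interval $T\subset[0,1)$ and a neighborhood $T'$ of it. The conclusions of (c) hold when $s(\xi_0)\in T$, provided the errors are small enough at all steps that start or end over $T'$. Indeed, counterexamples with errors tending to zero would accumulate on a full orbit in $\cN$, contradicting the description of $\mathcal I$ or the claim. Cover $[0,1)$ by such intervals, with the sets $T'$ locally finite. The bound $\delta(s)\le(1-s)/2$ ensures that one step changes $1-s$ by a factor at most $2$. So the resulting conditions on $\delta$ are locally finite and can all be met.
\end{proof}

\subsection{The map $F$}

For $s<1$ we write $z=y-\phi(s)$. We define a vertical drift $\chi+\alpha$ and a horizontal drift $\beta$.

By Lemma \ref{tubes}(a), the set
$$\{(x,s,y):(x,s)\in\overline\cU,\ |z|\le1-s\}\ \cup\ \{(x,1,y):(x,y)\in K\}$$
is closed in $D\times[0,2]\times[-1,2]$. Let $\chi\ge0$ be a smooth function with exactly this zero set, scaled so that $|\partial_y\chi|\le\frac13$.

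Next choose a smooth nonincreasing function $\varepsilon:[0,1)\to(0,\frac13]$, equal to a constant $\varepsilon_0$ on $[0,\kappa_0]$, with $\varepsilon(s)\le1-s$. Take it so small that, whenever $|z|\le\varepsilon(s)$,
\begin{equation}\label{eps}
|g_{s,y}(x)-g_s(x)|\le\delta(s)/2,\qquad\text{and}\qquad\chi>4\varepsilon(s)\ \text{ if }(x,s)\notin\cN.
\end{equation}
This is possible because $\overline\cU\subset\inte\cN$. Put
$$P=D\times[0,2]\times[-\varepsilon_0,2],\qquad\Pi=D\times[-\varepsilon_0,2],$$
and identify $\Pi$ with the face $\{s=0\}$ of $P$. Let
$$\cW=\Big\{(x,y)\in\Pi:\ x_1\in\bigcup_i\inte I_i',\ \ 0<y<\varepsilon_0\Big\}.$$

Choose three smooth functions:
\begin{itemize}
\item $b_0(x,y)$, positive on $\cW$ and negative outside $\overline\cW$;
\item $b_1(x,s,y)\ge0$, defined for $s<1$ and positive exactly when $(x,s)\in\cU$ and $|z|<\varepsilon(s)$;
\item $\gamma(s)\ge0$, positive exactly when $s<\kappa_0/2$.
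\end{itemize}
For $s<1$ put
$$\alpha=\eta_1(s)\big(4z^2-\varepsilon(s)^2\big),\qquad\beta=\eta_2(s)\big(z\,b_1+\gamma\,b_0\big),$$
where $\eta_1,\eta_2$ are positive smooth functions chosen below. Note that $\beta$ has the sign of $b_0$ when $s<\kappa_0/2$. It has the sign of $z$ when $(x,s)\in\cU$ and $|z|<\varepsilon(s)$. It vanishes in all other cases.

Define $F(x,s,y)=(x',s',y')$ by $x'=g_{s,y}(x)$ and
$$\begin{array}{lll}
s'=\max\{0,\,s+\beta\},&y'=\min\{2,\ \phi(s')+z+\alpha+\chi\}&\text{if }s<1,\\[3pt]
s'=s,&y'=\min\{2,\ y+\chi\}&\text{if }s\ge1.
\end{array}$$
We choose first $\eta_1\le1$ and then $\eta_2$ so that:
\begin{enumerate}
\item[(i)] $|\partial_y\alpha|\le\frac13$ and $|\beta|<\min\{\delta(s),\kappa_0\}/2$;
\item[(ii)] $|\varepsilon(s')-\varepsilon(s)|<3\eta_1(s)\varepsilon(s)^2$;
\item[(iii)] as $s\to1$, the functions $\alpha$, $\beta$ and $\phi(s+\beta)-\phi(s)$ of $(x,s,y)$ tend uniformly to zero, together with their derivatives up to order $r$.
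\end{enumerate}
On each compact interval of parameters, these conditions only require $\eta_1$ and then $\eta_2$ to be $C^r$-small. So they can be met with a locally finite partition of unity. By (iii), the map $F$ is continuous, and it is $C^r$ near every point where $s'>0$ and $y'<2$.

Suppose that $s<1$ and $y'<2$. Then $s'<1$, and $z'\triangleq y'-\phi(s')$ equals $z+\alpha+\chi$. Since $z\mapsto z+\alpha$ is increasing, (i), (ii) and \eqref{eps} give:
\begin{enumerate}
\item[(L1)] if $|z|\ge\varepsilon(s)$, then $z'>z$, $\varepsilon(s')=\varepsilon(s)$ and $\phi(s')=\phi(s)$;
\item[(L2)] if $z\ge-\varepsilon(s)$, then $z'>-\varepsilon(s')$;
\item[(L3)] if $|z|\le\varepsilon(s)$ and $(x,s)\notin\cN$, then $z'>3\varepsilon(s)>\varepsilon(s')$.
\end{enumerate}
By (L1) and (L2), we have $y'>-\varepsilon_0$ for $s<1$. The same holds for $s\ge1$, because there $\chi>0$ when $y<0$. So $F$ maps $P$ into itself.

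\subsection{The set $E$ and the action on homology}

Let $\Psi:\Pi\to\Pi$ be the map $(x,y)\mapsto(x',y')$ at $s=0$. It does not depend on $\eta_2$.

Suppose that $\Psi(x,y)\in\overline\cW$. Then $y<\varepsilon_0$ by (L1), and $x\in N_*$ by (L3). By (P1) and (P4), $\Phi_1(x_1)\in\bigcup I_i'$, so $x\in U_*$ and $\chi=0$. Thus, for some edge $e$, we have $x_1\in J_e$ and
\begin{equation}\label{psi}
\Psi(x,y)=\big(G_e(x_1),\,0,\,y+\alpha\big).
\end{equation}
Since $\alpha<0$ at $y=0$, we must have $y>0$. So $(x,y)\in\cW$. We have shown that
$$\Psi(\Pi\setminus\cW)\cap\overline\cW=\emptyset.$$

Enlarge the intervals $I_i'$ and $[0,\varepsilon_0]$ slightly to open intervals. This gives a set $\cW'\supset\overline\cW$ whose closure is still disjoint from $\Psi(\Pi\setminus\cW)$. Put
$$E=\{s=0,\ (x,y)\notin\cW'\}\cup\{y=2\}.$$
Then $(P,E)$ is a standard pair, with coordinates $(x_1,y)$ on $Q$ and $x_2$ on $Q'$.

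Near the first part of $E$ we have $s'=0$ and $(x',y')\notin\cW'$. Near the second part we have $y'=2$, because $\chi>0$ on it. So $F^{-1}(E)$ is a neighborhood of $E$, and $\Omega$ is compact.

If $s'=0$, then $\beta\le0$ and $s\le|\beta|$, so $(x,y)\notin\cW$. After decreasing $\eta_2$ near $0$, the point $(x',y')$ is so close to $\Psi(x,y)$ that it lies outside $\cW'$. Hence every image point with $s'=0$ or $y'=2$ lies in $E$. It follows that $F$ is $C^r$ near $\Omega$, and that $F(P)\cap\partial P\subset E\cup\{s=2\}$. On $\{s=2\}$ we have $\chi>0$, so all orbits there reach $E$. Therefore $\Omega\subset\inte P$. This proves item 2 of Theorem \ref{block}.

Forgetting $s$ is a homotopy equivalence from $(P,E)$ to $(\Pi,\Pi\setminus\cW')$, and it identifies $F_*$ with $\Psi_*$. The basis of $H_2$ consists of the $q$ rectangles of $\overline{\cW'}\cap\{x_2=0\}$. Take a point of $\cW$ in the rectangle $i'$. By \eqref{psi}, it has exactly one preimage in the rectangle $i$ for each edge $e$ from $i$ to $i'$. The local degree at this preimage is the sign of $e$. So $F_*=A$, which proves item 1.

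\subsection{The invariant measures}

Let $\mu$ be an ergodic measure on $\Omega$. On $\Omega$ the maximum and minimum in the definition of $F$ play no role. The sets $\{s<1\}$ and $\{s\ge1\}$ are both forward invariant, so one of them has full measure.

Suppose that $s\ge1$ almost everywhere. Then $\int\chi\,d\mu=\int(y'-y)\,d\mu=0$. So almost everywhere $s=1$, $y$ is constant and $x\in K_y$. By (P3), $\mu$ is periodic.

Now suppose that $s<1$ almost everywhere. By invariance,
\begin{equation}\label{means}
\int(z'-z)\,d\mu=0,\qquad\int\beta\,d\mu=0.
\end{equation}
By (L1), (L2) and ergodicity, each of the sets $\{z\ge\varepsilon(s)\}$ and $\{z\le-\varepsilon(s)\}$ has measure $0$ or $1$. Since $z'>z$ on both, they have measure $0$. So $|z|<\varepsilon(s)$ almost everywhere, and then $(x,s)\in\cN$ almost everywhere by (L3). Passing to the natural extension, we see that almost every point lies on a full orbit along which these two properties hold. By \eqref{eps} and (i), Lemma \ref{tubes}(c) applies to the $(x,s)$-coordinates of this orbit.

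Consider the set
$$\mathcal A=\{(x,s)\in\cU,\ -\varepsilon(s)<z\le0\}.$$
On $\mathcal A$ we have $\beta\le0$ and $\chi=0$. So for almost every point of $\mathcal A$, Lemma \ref{tubes}(c) gives $(x',s')\in\cU$, while $z'=z+\alpha<0$. The image therefore lies in $\mathcal A\cap\{z<0\}$, where $\beta<0$. If $\mu(\mathcal A)>0$, ergodicity gives $\beta<0$ almost everywhere, which contradicts \eqref{means}. So $\mu(\mathcal A)=0$.

Consequently $\beta>0$ at almost every point with $(x,s)\in\cU$. At almost every other point, Lemma \ref{tubes}(c) gives $s\in T_j$ for some $j\ge1$, and so $\beta=0$. By \eqref{means}, almost everywhere $(x,s)\notin\cU$ and $s$ is a constant belonging to some $T_j$.

By (P1), the coordinate $x$ then evolves under $g_s$. Its distribution is an ergodic measure on $\cN_s\setminus\cU_s$, which is periodic by Lemma \ref{tubes}(b). So $\mu$ is carried by finitely many segments in the $y$ direction. On each of them $y'$ is an increasing function of $y$, because $|\partial_y(\alpha+\chi)|\le\frac23$. Hence $\mu$ is periodic. This proves item 3.

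\subsection{Higher dimensions}\label{higher}

For general $d$ and $k$, replace $Q$ by $Q\times[-1,1]^{k-2}$ and $O_i$ by $O_i\times(-\frac34,\frac34)^{k-2}$, and add the new faces to $\Sigma$. Replace $Q'$ by $Q'\times[-1,1]^{d-k-2}$. Let $F$ double each new coordinate of $Q$ and truncate the result to $[-1,1]$. Let it send each new coordinate of $Q'$ to $0$. The new set $\Omega$ is the old one times the origin, and the action on homology is still $A$ by the K\"unneth formula. The three properties persist, and Theorem \ref{block} is proved.\qed

\section{Proof of Theorem \ref{global}}

We first place a standard pair along a family of handles.

\begin{Lemma}\label{embed}
Let $N$ be a compact orientable $d$-manifold with connected boundary, obtained from $N_0$ by attaching $q$ handles of index $k$, where $2\le k\le d-2$. Let $N^+$ be $N$ with an outer collar added. Let $(P,E)$ be a standard pair of dimension $d$, index $k$ and rank $q$.

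There are a smooth embedding $P\subset\inte N^+$ and a compact polyhedron $L\subset\inte N^+$ such that $P\cap L=E$ and $L$ deformation retracts onto $N_0$. Moreover, the map
$$H_k(P,E)\to H_k(N^+,L)\cong H_k(N,N_0)$$
sends the standard basis to the basis given by the oriented handles.
\end{Lemma}

\begin{proof}
Let $Q_i$ be the part of $Q$ lying over a small interval around the projection of $\overline{O_i}$ on the first axis. The $i$-th handle $D^k\times D^{d-k}$ meets $\partial N$ in $D^k\times S^{d-k-1}$. Embed $Q_i\times Q'$ in this set as the product of an orientation preserving embedding $Q_i\to\inte D^k$ and an embedding $Q'\to S^{d-k-1}$. Reflecting the second factor where necessary, we make these $q$ embeddings induce the same orientation on $\partial N$.

Remove from $\partial N$ these boxes and the sets $\overline{O_i}\times S^{d-k-1}$. What is removed collapses onto the belt spheres, which have codimension $k\ge2$. So the rest is connected. Joining consecutive boxes by disjoint tubes in it, we obtain an embedding of $Q\times Q'$ in $\partial N$. Extend it to $P$ along the collar.

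Let $L_0$ be $N$ with the sets $O_i\times D^{d-k}$ removed, and put $L=L_0\cup E$. Then $P\cap L=E$. The set $L$ deformation retracts onto $L_0$ along the collar, and $L_0$ deformation retracts onto $N_0$. The statement on homology holds by construction.
\end{proof}

Let $M^\circ$ denote the complement of an open ball in $M$.

\begin{Proposition}\label{punctured}
The map $f_0$ is homotopic to a continuous map $f$ that is tame on $M^\circ$ and whose ergodic measures on $M^\circ$ are all periodic.
\end{Proposition}

\begin{proof}
If $M^\circ$ is contractible, make $f$ constant on $M^\circ$, with value in $\inte M^\circ$. This covers $d\le3$, and also $d=4$ when $H_2(M)=0$. In the other cases we use Theorem \ref{block}. For a map $F$ given by that theorem, $V$ denotes a compact polyhedral neighborhood of $E$ in $P$ with $F(V)\subset E$.

\medskip
\emph{The case $d\ge5$.} By \cite[Theorem 8.1]{Mil65}, applied from both ends, $M$ has a handle decomposition with one $0$-handle, one $d$-handle, and no handles of index $1$ or $d-1$. Let $M_1$ be the $0$-handle. Let $M_k$ be obtained from $M_{k-1}$ by adding the $k$-handles and an outer collar; if there are no $k$-handles, put $M_k=M_{k-1}$. All these manifolds are simply connected with connected boundary, and we may take $M^\circ=M_{d-2}$.

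We arrange by induction that $f$ is tame on $M_k$, with only periodic ergodic measures there. For $k=1$, make $f$ constant on $M_1$, with value in its interior. Suppose the claim holds for $k-1$, and that there are $k$-handles. By cellular approximation relative to $M_{k-1}$, we may assume that $f(M_k)\subset M_k$. Let $A$ be the matrix of $f$ on $H_k(M_k,M_{k-1})$. Take $(P,E)$ and $F$ from Theorem \ref{block}, and apply Lemma \ref{embed} with $N_0=M_{k-1}$ and $N^+=M_k$.

The polyhedron $X=L\cup P$ is simply connected, and its inclusion in $M_k$ is a homology equivalence. By Whitehead's theorem there is a deformation retraction $\pi:M_k\to X$. Extend the deformation retraction of $L$ onto $M_{k-1}$ to a homotopy of the identity of $X$, and let $\pi':X\to X$ be its end. The map $f'=\pi\circ f\circ\pi'$ sends $X$ to $X$ and $L$ into $M_{k-1}$. It equals $f$ on $M_{k-1}$ and is homotopic to $f|_X$.

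The maps $f'|_P$ and $F$ send $(P,E)$ to $(X,L)$ and agree on $H_k$. Since $L$ is simply connected, the relative Hurewicz theorem gives $\pi_k(X,L)\cong H_k(X,L)$. So there is a homotopy of pairs from $F$ to $f'|_P$. Restrict it to $E$, and extend this restriction to a homotopy of $F|_V:V\to L$ that is constant on the frontier of $V$. We obtain a map $F':P\to X$ with
$$F'=F\text{ outside }V,\qquad F'(V)\subset L,\qquad F'=f'\text{ on }E.$$
The maps $F'$ and $f'|_P$ are the ends of two homotopies of $F$ that agree on $E$. So they are homotopic relative to $E$.

Let $f''$ be $f'$ on $L$ and $F'$ on $P$. By homotopy extension, we may change $f$ so that $f=f''\circ\pi$ on $M_k$. This does not alter $f$ on $M_{k-1}$, and now $f(M_k)\subset X\subset\inte M_k$. A full orbit in $M_k\setminus M_{k-1}$ lies in $X$ and avoids $L$, hence also avoids $V$. So it lies in $\Omega$. Since $f=F$ near $\Omega$, Lemma \ref{tame}(1) completes the induction.

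\medskip
\emph{The case $d=4$.} Here $M^\circ$ has the homotopy type of a bouquet of $q$ two-spheres. Represent a basis of $H_2(M^\circ)=H_2(M)$ by generically immersed spheres in $\inte M^\circ$, and join them by arcs to get a connected set. Let $N$ be a regular neighborhood of this set. Removing a small disc from each sphere leaves a complex that collapses onto a graph. So $N$ is obtained from a thickened graph $N_0$ by attaching $q$ two-handles, along curves that are null-homotopic in $N_0$.

Let $A$ be the matrix of $f_0$ in this basis. Apply Theorem \ref{block} and Lemma \ref{embed}, and put $X=L\cup P$. Let $Y$ be the union of $P$ and an abstract cone over $E$. It has the homotopy type of a bouquet of $q$ two-spheres. The inclusion $E\to L$ is null-homotopic, because the attaching curves are. So the inclusion of $P$ extends to a map $\iota:Y\to X$ that sends the cone into $L$ and its vertex into $\inte N_0$. Since $H_2(L)=0$, this map sends the standard basis of $H_2(Y)$ to the chosen basis of $H_2(M)$.

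Define $\tilde F:X\to Y$ as follows. It equals $F$ on $P\setminus V$, and it sends $L$ to the vertex of the cone. On $V$ it interpolates along the lines of the cone. The space $X$ has the homotopy type of a bouquet of circles and two-spheres, and $H_2(X)\to H_2(M^\circ)$ is an isomorphism. Maps from $X$ or from $M^\circ$ to the simply connected space $Y$ are classified up to homotopy by their action on $H_2$. Therefore $\tilde F$ extends to $M^\circ$.

The map $\iota\circ\tilde F:M^\circ\to M$ acts on $H_2$ by $A$, so it is homotopic to $f_0|_{M^\circ}$. Extend it to a map $f$ of $M$ homotopic to $f_0$. This map sends $M^\circ$ into $X$, sends $V$ into $L$, and sends $L$ to a point of $\inte N_0$. As before, $\Inv(M^\circ\setminus N_0)=\Omega$ and $f=F$ near $\Omega$. We conclude by Lemma \ref{tame}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Take $f$ from Proposition \ref{punctured}. Let $B=\overline{M\setminus M^\circ}$ and let $B^+$ be a slightly larger concentric ball. By the relative Hurewicz theorem, $\pi_d(M,\inte M^\circ)\cong\Z$, and the class of $f|_B$ is $\deg f_0$. So, by a homotopy supported in $B$, we can arrange the following. There are $|\deg f_0|$ disjoint balls in $\inte B$, each mapped onto $B^+$ by a similarity, and the rest of $B$ is mapped into $\inte M^\circ$.

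The map $f$ is smooth near $\Inv(M\setminus M^\circ)$. On this set it is conjugate to the one-sided full shift on $|\deg f_0|$ symbols, which is empty or a fixed point when $|\deg f_0|\le1$. By Lemma \ref{tame}(1), $f$ is tame on $M$.

By Lemma \ref{tame}(2), we may replace $f$ by a homotopic $C^r$ map, each of whose ergodic measures is periodic or is carried by this shift. The variational principle gives $\htop(f)\le\log^+|\deg f_0|$. The opposite inequality is \eqref{mp}.
\end{proof}

\end{document}
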